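\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\reals}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\sep}{sep}

\title{Computational limits of community recovery\\ in dense stochastic block models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $n^{o(1)}$, the threshold for polynomial time community recovery in dense stochastic block models on $n$ nodes. The result covers any connectivity matrix and any fixed number of communities of size at least $\sqrt n$. Above the threshold, spectral clustering or a count of small trees separates two of the communities. Below it, no polynomial time algorithm beats random guessing, assuming the partite planted clique conjecture. In particular, that conjecture implies the planted dense subgraph recovery conjecture for dense graphs, so spectral clustering is optimal for finding one community. Assuming only the ordinary planted clique conjecture, we show that the spectral rate $K/n$ is the best polynomial time rate for estimating a block model with $K\le\sqrt n$ blocks, although the minimax rate is $\log K/n$. The main tool is a martingale construction that lets a reduction simulate the detectable part of a signal without knowing the signal.
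\end{abstract}

\section{Introduction}\label{sec:intro}

A network records which pairs among $n$ units interact, and one of the first questions asked of such data is whether the units fall into groups. The standard setting for this question is the stochastic block model (SBM) of \citet{HLL}. Each node carries an unobserved label, and edges appear independently with probabilities determined by the labels of their endpoints.

Spectral clustering estimates the labels from the leading eigenvectors of the adjacency matrix. \citet{LR} gave an error bound for it that tracks all the parameters of the model. Consider the simplest case, a single community of size $s\le n/2$ with edge probability $p$ inside it and a constant edge probability $q$ elsewhere. Their bound gives consistent recovery as soon as
\begin{equation}\label{eq:spec}
(p-q)^2\gg n/s^2 .
\end{equation}
They pointed out that for $p=1$ this is the presumed computational barrier of the planted clique problem. They also asked for a theory in which all methods and all parameters can be compared.

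The statistical side of such a theory is now well developed [\citet{GLZ,CX,ZZ}]. For instance, exhaustive search finds the community once $(p-q)^2\gg\log n/s$, which is far weaker than \eqref{eq:spec} for small communities. Spectral methods have also been refined, down to bounded degrees [see, e.g., \citet{DM}]. But for $s\ge\sqrt n$ no polynomial time method is known to improve on the order of \eqref{eq:spec}. \citet{CX} conjectured that none does. This statement is now called the \emph{planted dense subgraph recovery conjecture}, and it has itself been used as a hardness assumption [\citet{BBH18}].

The conjecture holds for estimators that are polynomials of low degree [\citet{SW22,SoW}], and \citet{Li} derives such recovery bounds from the low degree heuristic. It has been an open problem to deduce it from the hardness of planted clique [\citet{MW,HWX,BJ}]. The obstacle is that reductions typically show that a model cannot be told apart from an Erd\H{o}s--R\'enyi graph. Here this is false: for $s\gg\sqrt n$, the number of edges reveals that a community is present long before \eqref{eq:spec} holds. The best reduction we know of, due to \citet{BJ}, covers half of the gap between detection and \eqref{eq:spec} on the logarithmic scale.

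In this paper we close the gap, under the same assumption, and we treat general block models. Our contributions are as follows.

First, we find the polynomial time threshold of every dense SBM with a fixed number of communities of size at least $\sqrt n$ (Theorem~\ref{thm:main}). It is governed by the larger of two signal-to-noise ratios, one for eigenvectors and one for counts of rooted trees. The lower bound assumes the partite planted clique conjecture of \citet{BB}. It yields the recovery conjecture for dense graphs up to a power of $\log n$, also when polynomially many communities are planted in a background (Corollary~\ref{cor:pds}).

Second, assuming only the ordinary planted clique conjecture, we prove the same threshold when the excess edge probabilities inside the community may vary by a constant factor (Theorem~\ref{thm:graded}). We deduce that the spectral rate $K/n$ for estimating a $K$-block model cannot be improved by any power of $n$ in polynomial time (Theorem~\ref{thm:rate}).

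The new ingredient is a centering lemma (Lemma~\ref{lem:center}). It splits the graph into two parts. One part carries the features that make detection easy, and can be simulated from very weak side information about the labels. The other has mean zero given that side information, and can be built from a planted clique instance by methods close to those of \citet{BB}.

Section~\ref{sec:prelim} introduces the model and the hardness assumptions. Section~\ref{sec:sbm} states the results for general block models, and Section~\ref{sec:graded} those that need only the ordinary planted clique conjecture. The reduction is given in Section~\ref{sec:proof}. Section~\ref{sec:disc} describes what remains open, and the Appendix contains the remaining proofs.

\emph{Notation.} We write $L=\log n$. The symbol $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_F$ is the Frobenius norm, and $\|\cdot\|_\infty$ is the largest absolute entry. The vector of ones is $\one$, and $\one_S$ is the indicator vector of $S$. Vectors in $\reals^K$ are viewed as functions on $[K]=\{1,\dots,K\}$, and their products and exponentials are pointwise. Constants $C,c>0$ depend only on quantities declared fixed. Inequalities are meant for large $n$, and ``with high probability'' means with probability $1-o(1)$.

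\section{Preliminaries}\label{sec:prelim}

\subsection{Model setup}
An SBM is given by a probability vector $\pi$ on $[K]$ and a symmetric matrix $B\in[0,1]^{K\times K}$, both of which may depend on $n$. The labels $g_1,\dots,g_n$ are independent with law $\pi$. The membership matrix $\Theta\in\{0,1\}^{n\times K}$ has $\Theta_{ia}=1$ if and only if $g_i=a$. Given the labels, the entries $A_{ij}$, $i<j$, of the adjacency matrix are independent Bernoulli variables with means $P_{ij}$, where $P=\Theta B\Theta^T$. The communities are $G_a=\{i:g_i=a\}$, with sizes $n_a$.

We measure a clustering $\hat g:[n]\to[K]$ by its \emph{separation}
\[
\sep(\hat g)=\max_{a,b\in[K]}\ \max_{I\subseteq[K]}
\left(\frac{|G_a\cap\hat g^{-1}(I)|}{n_a}-\frac{|G_b\cap\hat g^{-1}(I)|}{n_b}\right),
\]
which is essentially the criterion of \citet{AS}. Random guessing has separation $o_P(1)$. Separation $1-o_P(1)$ means that some two communities are told apart almost perfectly. For $K=2$ this says that a vanishing fraction of each community is misclustered.

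Our lower bounds use a stronger notion. A random set $S\subseteq[n]$ with $\E|S|=s$ is \emph{hidden} if every polynomial time algorithm that maps $A$ to a list $\mathcal L$ of subsets of $[n]$ satisfies
\begin{equation}\label{eq:hidden}
\max_{\hat S\in\mathcal L}\Bigl|\,|\hat S\cap S|-\frac sn|\hat S|\,\Bigr|=o_P(s).
\end{equation}
Thus even the best of polynomially many guesses overlaps $S$ as a random set would. If $K$ is fixed, $\min_an\pi_a\to\infty$ and all communities are hidden, then every polynomial time clustering has separation $o_P(1)$.

\subsection{Eigenvectors and tree counts}\label{sec:snr}
Fix $q_0>0$, take a reference density $q\in[q_0,1-q_0]$, and let $F=B-q\one\one^T$. Define an operator on $\reals^K$ by
\[
(\cF f)(a)=\sqrt n\sum_bF_{ab}\pi_bf(b).
\]
It is self-adjoint for the norm $\|f\|_\pi=(\sum_a\pi_af(a)^2)^{1/2}$. Let $\sigma$ be its operator norm. Note that
\begin{equation}\label{eq:entry}
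|F_{ab}|\sqrt{n\pi_a\pi_b}\le\sigma\qquad\text{for all }a,b.
\end{equation}
The signal $\Theta F\Theta^T$ has norm about $\sigma\sqrt n$. For the noise, Theorem 5.2 of \citet{LR} gives
\begin{equation}\label{eq:noise}
\pr\bigl(\|A-P\|\le C\sqrt n\mid\Theta\bigr)\ge1-n^{-1}.
\end{equation}
So $\sigma$ is the signal-to-noise ratio of spectral clustering.

A node may also be recognized by its degree, by the degrees of its neighbors, and so on. For a finite rooted tree $T$ with $e(T)$ edges, give its vertices independent labels with law $\pi$ and set
\[
\varphi_T(a)=n^{e(T)/2}\,\E\Bigl[\prod_{uv\in T}F_{g_ug_v}\Bigm|g_{\rm root}=a\Bigr],
\qquad
\theta=\sup_{e(T)\ge1}\|\varphi_T\|_\infty^{1/e(T)}.
\]
The number $\varphi_T(a)$ is the mean of a normalized signed count of copies of $T$ rooted at a node of $G_a$. The tree with one vertex has $\varphi_T=\one$. Gluing two trees at their roots multiplies their functions, and adding a new root above the old one applies $\cF$. Trees play a similar role in the analysis of message passing [see \citet{MoW}].

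Both ratios are at most the operator norm of $\cF$ for $\|\cdot\|_\infty$:
\begin{equation}\label{eq:kappa}
\max(\sigma,\theta)\le\kappa:=\sqrt n\,\max_a\sum_b\pi_b|F_{ab}|.
\end{equation}

\begin{example}\label{ex:pds}
For one planted community, $K=2$, $\pi_1=s/n$, $F_{11}=p-q$, and the other entries of $F$ vanish. Then $\sigma=\theta=\kappa=s|p-q|/\sqrt n$, as in \eqref{eq:spec}.
\end{example}

\begin{example}\label{ex:tree}
If $F\pi=0$, so that all expected degrees agree, then $\theta=0$ and only $\sigma$ matters. On the other hand, let $K=3$, $\pi_1=\pi_2$ and $\pi_3=n^{-1/2}$. Let $F_{11}=-F_{22}=n^{-0.6}$, $F_{13}=-F_{23}=n^{-0.3}$ and $F_{12}=F_{33}=0$. Both $\sigma$ and the degree signal $\|\cF\one\|_\infty$ tend to zero. Yet the path of length two has $\varphi_T(3)\asymp n^{0.1}$.
\end{example}

\subsection{Hardness assumptions}\label{sec:pc}
The planted clique problem [\citet{Jer,AKS}] is to test whether a graph is $G(N,1/2)$, or $G(N,1/2)$ with a clique added on a uniformly random set of $k$ vertices. In the \emph{partite} version [\citet{BB}], the vertices are divided into $k$ known parts of equal size, and the clique takes one uniformly random vertex from each part.

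The \emph{planted clique conjecture} states that along any sequence with $N\to\infty$ and $k=o(\sqrt N)$, the acceptance probabilities of a polynomial time test under the two hypotheses differ by $o(1)$. The \emph{partite planted clique conjecture} states the same for the partite version, and implies the ordinary one. The \emph{weak form} of either conjecture asks this only for $k\le N^{1/2-\varepsilon}$, for every fixed $\varepsilon>0$.

Throughout, algorithms are randomized and may use advice of polynomial length that depends only on the parameters. As is customary, we describe them using real arithmetic and Gaussian samples. Our reduction maps graphs to graphs, and running it with polynomially many bits of precision changes its output by $o(1)$ in total variation.

\section{Stochastic block models}\label{sec:sbm}

Our main result says that the polynomial time threshold lies at $\max(\sigma,\theta)=n^{o(1)}$.

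\begin{theorem}\label{thm:main}
Consider an SBM with $K$ fixed and $\min_a\pi_a\ge n^{-1/2}$. Let $q=\pi^TB\pi$, assume $q\in[q_0,1-q_0]$, and fix $\varepsilon>0$.
\begin{enumerate}
\item[(i)] If $\sigma\to\infty$ or $\theta\ge n^\varepsilon$, then some polynomial time clustering has separation $1-o_P(1)$.
\item[(ii)] If $\max(\sigma,\theta)\le(\log n)^{-10}$ and the partite planted clique conjecture holds, then every community is hidden. In particular, every polynomial time clustering has separation $o_P(1)$.
\end{enumerate}
Part (ii) also holds for any other reference density $q\in[q_0,1-q_0]$. When $\max(\sigma,\theta)\le n^{-\varepsilon}$, it needs only the weak form of the conjecture.
\end{theorem}

Part (ii) is proved in Section~\ref{sec:proof}. Part (i) is unconditional and more routine, and is proved in Appendix~\ref{app:upper}. The theorem puts no condition on the rank of $B$, on the signs of the entries of $F$, or on the expected degrees. We have not optimized the power of the logarithm.

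The next corollary concerns the planted clustering model of \citet{CX}, in which the community sizes are known exactly. The case $r=1$ is the planted dense subgraph recovery conjecture for dense graphs.

\begin{corollary}\label{cor:pds}
Let $S_1,\dots,S_r$ be uniformly random disjoint subsets of $[n]$ of size $s$, where $\sqrt n\le s=o(n)$ and $rs\le n/2$. Join two nodes with probability $p$ if they lie in the same set, and with probability $q\in[q_0,1-q_0]$ otherwise. Assume the partite planted clique conjecture and
\[
\frac{s|p-q|}{\sqrt n}\le(\log n)^{-11}.
\]
Then every polynomial time algorithm that outputs a list of sets of size at most $2s$ satisfies $\max_{\hat S}|\hat S\cap S_1|=o_P(s)$.
\end{corollary}

By symmetry, such an algorithm misses all but a vanishing fraction of the communities. For $r=1$, Corollary 3.2 of \citet{LR} bounds the relative error of spectral clustering in each community by $Cn/(s^2(p-q)^2)$. Hence the signal that spectral clustering requires is optimal among polynomial time methods, up to a power of $\log n$, for every $s$ in this range. For $rs\asymp n$ the threshold reads $(p-q)^2\approx r^2/n$, so a quadratic dependence on the number of communities cannot be avoided in this model.

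We compare with earlier reductions for $r=1$, ignoring logarithms. \citet{MW}, \citet{HWX} and \citet{BBH18} prove hardness of detection, which in the dense case covers $(p-q)^2\ll n^2/s^4$. \citet{BJ} assume the partite conjecture and use a null model with the same edge density. They reach $(p-q)^2\ll n^{3/2}/s^3$, beyond which the variance of the degrees tells the two models apart. Corollary~\ref{cor:pds} reaches $n/s^2$. At $s=n^{3/4}$ the three bounds are $n^{-1}$, $n^{-3/4}$ and $n^{-1/2}$, and the first two do not go past the statistical limit $1/s$.

\citet{BB} reach the spectral threshold for a two-block model whose entries are tuned so that all expected degrees agree. Detection is then hard as well. This is the case $\theta=0$ of Example~\ref{ex:tree}, where no centering is needed.

\section{Block models under the ordinary planted clique conjecture}\label{sec:graded}

The partite structure is used only to generate labels with an arbitrary law. It can be dropped if nodes may belong to the community with different strengths.

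Fix $\varepsilon>0$ and let $J=\lceil5/\varepsilon\rceil$. In the \emph{graded model} the labels take values in $\{0,1,\dots,J\}$, and
\[
\pi_j=\rho^j\quad(1\le j\le J),\qquad P_{ij}=q+\mu g_ig_j,
\]
where $\mu>0$ and $q\in[q_0,1-q_0]$. The community is $S=\{i:g_i\ge1\}$. For $\rho\to0$ it has about $\rho n$ nodes, almost all of them with label $1$. The edge probabilities lie in $[q+\mu,q+J^2\mu]$ inside $S$ and equal $q$ elsewhere.

\begin{theorem}\label{thm:graded}
In the graded model, suppose that $n^{-1/2}\le\rho\le n^{-\varepsilon}$ and $\mu\rho\sqrt n\le(\log n)^{-11}$. If the planted clique conjecture holds, then $S$ is hidden. When $\mu\rho\sqrt n\le n^{-c}$ for a fixed $c>0$, the weak form suffices.
\end{theorem}

This is again the spectral threshold. If $\mu\rho\sqrt n\to\infty$, then by \eqref{eq:noise} the leading eigenvector of $A-q\one\one^T$ is within $o_P(1)$ of $\pm g/\|g\|$, and its $\lfloor\rho n\rfloor$ largest absolute entries recover almost all of $S$.

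\subsection{Estimating the edge probabilities}
For an estimator $\hat P$ define the worst case risk
\[
R_K(\hat P)=\sup_{\Theta,B}\ \E\Bigl[n^{-2}\sum_{i\ne j}(\hat P_{ij}-P_{ij})^2\Bigm|\Theta\Bigr],
\]
where the supremum is over all block models with at most $K$ blocks. \citet{GLZ} proved that
\begin{equation}\label{eq:glz}
\inf_{\hat P}R_K(\hat P)\asymp\frac{K^2}{n^2}+\frac{\log K}n .
\end{equation}
For $2\le K\le\sqrt n$ this is of order $\log K/n$. It is attained by a least squares estimator that searches over all partitions.

\begin{theorem}\label{thm:rate}
Let $2\le K\le\sqrt n$. The best rank $K$ approximation of $A$, with entries clipped to $[0,1]$, has risk at most $CK/n$. If the weak planted clique conjecture holds, then for every fixed $\varepsilon>0$ every polynomial time estimator satisfies
\[
R_K(\hat P)\ge K/n^{1+\varepsilon}\qquad\text{for all large }n.
\]
\end{theorem}

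\subsubsection*{Comparisons with existing work}
The upper bound in Theorem~\ref{thm:rate} is standard [see \citet{Xu}]. \citet{LG} proved a matching lower bound for estimators of low degree, and Theorem~\ref{thm:rate} covers all polynomial time estimators. \citet{CLR} derived the spectral threshold for submatrix localization from planted clique, for algorithms that must handle a broad class of noise distributions. In Theorem~\ref{thm:graded} the edges are independent Bernoulli variables. \citet{BBH18} reach the spectral threshold for rank one signals with entries of both signs, for which detection is also hard. In the graded model the signal is nonnegative, and detection can be easy.

\section{Proof of the main results}\label{sec:proof}

We prove Theorem~\ref{thm:main}(ii) and Theorem~\ref{thm:graded} together. The argument has three parts: (1) center the model, (2) turn a planted clique instance into a Gaussian matrix, and (3) map that matrix to the centered signal.

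In the setting of Theorem~\ref{thm:main}(ii), put $\delta=\max(\sigma,\theta,1/n)$. In the setting of Theorem~\ref{thm:graded}, put $F_{ab}=\mu ab$ and $\delta=\max(\kappa,1/n)$, and note that $\mu\rho\sqrt n\le\kappa\le2J\mu\rho\sqrt n$. In both settings $\delta\le L^{-10}$ and $\|F\|_\infty\le C\delta$; in the first, the latter follows from \eqref{eq:entry}. We use planted clique instances with
\begin{equation}\label{eq:kN}
k=\lceil L^4\delta\sqrt n\rceil,\qquad m=\lceil n/k\rceil,\qquad N=km .
\end{equation}
Then $n\le N\le2n$ and $k\le2L^{-6}\sqrt n$. If $\delta$ is polynomially small, then so is $k/\sqrt N$.

\subsection{Centering by side information}
Call a norm $\|\cdot\|_*$ on $\reals^K$ \emph{admissible} if $\|\one\|_*=1$ and, for all $f$ and $h$,
\[
\|f\|_\infty\le\|f\|_*,\qquad\|fh\|_*\le\|f\|_*\|h\|_*,\qquad\|\cF f\|_*\le\delta\|f\|_* .
\]
If $\kappa\le\delta$, as in the graded model, the supremum norm is admissible. The next lemma covers the other setting and explains the role of $\theta$.

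\begin{lemma}\label{lem:norm}
If $\max(\sigma,\theta)\le\delta$, then an admissible norm exists.
\end{lemma}

\begin{proof}
Consider the set consisting of the functions $\delta^{-e(T)}\varphi_T$, for all rooted trees $T$, and the ball $\{f:\|f\|_\pi^2\le\min_a\pi_a\}$. It contains $\one$, and its elements are bounded by one. It is closed under products, because trees can be glued at their roots and the ball is preserved by multipliers bounded by one. It is closed under $\cF/\delta$, because a new root can be added to a tree and $\sigma\le\delta$. Its closed symmetric convex hull inherits these properties and contains a neighborhood of $0$. Take this hull as the unit ball.
\end{proof}

For any $n\times K$ matrix $\Pi$, writing $U=\Theta-\Pi$, we have
\begin{equation}\label{eq:split}
\Theta F\Theta^T=UFU^T+\bigl(\Pi F\Theta^T+\Theta F\Pi^T\bigr)-\Pi F\Pi^T .
\end{equation}
The reduction does not know $\Theta$. If $\Pi$ is the mean of $\Theta$ given what it does know, then the first term is centered and the last is known. The middle term is the obstacle. The following lemma says that it can be simulated, at a small noise level.

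\begin{lemma}[Centering]\label{lem:center}
Suppose that $K$ is fixed, $\delta\le L^{-10}$, and an admissible norm exists. There is a random element $\cH$, jointly distributed with $\Theta$, that determines an $n\times K$ matrix $\Pi$ and an array $Z=(Z_{ij})_{i<j}$ with the following properties.
\begin{enumerate}
\item[(a)] The triple $(\cH,\Pi,Z)$ can be sampled in polynomial time. Given $\cH$, the labels are independent and $\pr(g_i=a\mid\cH)=\Pi_{ia}$.
\item[(b)] With high probability,
\begin{equation}\label{eq:flat}
|\Pi_{ia}/\pi_a-1|\le1/L\qquad\text{for all }i,a.
\end{equation}
\item[(c)] There is an array $W^{(1)}$ of independent $N(0,1/(2L^2))$ variables, which is a function of $(\Theta,\cH)$ and is independent of $\Theta$, such that with high probability
\[
\max_{i<j}\bigl|Z_{ij}-(\Pi F\Theta^T+\Theta F\Pi^T)_{ij}-W^{(1)}_{ij}\bigr|\le n^{-4}.
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:center}. Here is the idea. A noisy copy of $\Pi F\Theta^T$ can be made from a weak Gaussian observation of each label. That observation changes the conditional mean $\Pi$, and so creates a new term to simulate. The new term is smaller, so a weaker observation suffices for it. After $O(\log n)$ rounds the remainder is negligible. Each round uses fresh noise with coefficients fixed by the past. The accumulated noise is therefore a martingale, which can be completed to an exactly Gaussian array.

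The rounds resemble the iterative conditioning of \citet{Bol} and the observation process of stochastic localization [\citet{El}]. To our knowledge, their use inside a reduction is new.

\subsection{From a clique to a Gaussian matrix}
Let $z\in\{0,1\}^{4N}$ be the indicator of a uniformly random set of size $k$. In the partite case, $[4N]$ is divided into $k$ parts of size $4m$, and the set has one uniformly random element in each part. Let $W^{(0)}$ be an independent symmetric $4N\times4N$ matrix with independent $N(0,1)$ entries on and above the diagonal.

\begin{lemma}\label{lem:gauss}
In both the ordinary and the partite case, there is a polynomial time map from graphs on $N$ vertices to symmetric matrices $X_0$ with the following property. Up to $o(1)$ in total variation, $X_0$ has the law of $LW^{(0)}$ under the null hypothesis, and the law of $zz^T+LW^{(0)}$ when a clique is planted.
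\end{lemma}

This step is known. It combines the rejection kernels of \citet{MW} and \citet{BBH18} with the planting of diagonals in \citet{BBH19} and \citet{BB}. We include a proof in Appendix~\ref{app:gauss}.

\subsection{From the Gaussian matrix to the centered signal}
Denote by $S_c$ the sets that we want to show are hidden: the $K$ communities in Theorem~\ref{thm:main}, or the single set $S$ in Theorem~\ref{thm:graded}. Let $s_c\ge\sqrt n$ be their expected sizes in the model. Take $z$ partite in the first setting and ordinary in the second.

\begin{lemma}\label{lem:spread}
Let the rows of $\Pi$ be probability vectors that satisfy \eqref{eq:flat}. One can sample in polynomial time, independently of $z$, matrices $M_c\in\reals^{n\times4N}$ and a linear map $\Psi$ from symmetric $4N\times4N$ matrices to $n\times n$ matrices. On the same probability space there are independent labels $g_i$ with laws $(\Pi_{ia})_a$. The following properties hold uniformly in $\Pi$.
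\begin{enumerate}
\item[(a)] Always, $\|\Psi(X)\|_F\le L^{-5/2}\|X\|_F$ for all $X$.
\item[(b)] With high probability, $\|\Psi(zz^T)-UFU^T\|_\infty\le n^{-4}$, and
\[
\Bigl|\,|\hat S\cap S_c|-\frac{s_c}n|\hat S|-\one_{\hat S}^TM_cz\Bigr|\le\frac{2s_c}L\qquad\text{for all $c$ and all }\hat S\subseteq[n].
\]
\item[(c)] For each fixed $\hat S$ and $c$, $\pr\bigl(\|\one_{\hat S}^TM_c\|_\infty>s_c/(kL)\bigr)\le e^{-L^2}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:spread}. In the partite case it is a random version of the Bernoulli rotations of \citet{BB}. Each vertex of the clique instance proposes labels for a block of nodes, and the proposals of the clique vertices are the true ones. In the ordinary case the label of a node is a sum of $k$ contributions, and we use infinite divisibility.

\subsection{Proof of the lower bounds}
We will use the following operation. If a centered Gaussian vector has a known covariance $\Sigma\preceq vI$, we can \emph{complete} it to $N(0,vI)$ by adding an independent $N(0,vI-\Sigma)$ vector.

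\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and Theorem~\ref{thm:graded}]
Take any polynomial time algorithm that outputs a list $\mathcal L$. From it we build the following test for the planted clique problem with parameters \eqref{eq:kN}.

\begin{center}
\fbox{\parbox{0.92\textwidth}{
\begin{center}\textsf{Algorithm 1: A planted clique test from a recovery algorithm}\end{center}
\textbf{Input:} A graph on $N$ vertices.\\
\textbf{Output:} ``Planted'' or ``null.''
\begin{enumerate}
\item Sample $(\cH,\Pi,Z)$ by Lemma~\ref{lem:center}. If \eqref{eq:flat} fails, output ``null.''
\item Compute $X_0$ by Lemma~\ref{lem:gauss}. Sample $(M_c)$ and $\Psi$ by Lemma~\ref{lem:spread}.
\item Let $X$ be the part of $\Psi(X_0)$ above the diagonal, plus noise that completes the same part of $\Psi(LW^{(0)})$ to covariance $I/(2L^2)$.
\item For $i<j$ set $Y_{ij}=X_{ij}+Z_{ij}-(\Pi F\Pi^T)_{ij}$. Draw $A_{ij}$ independently with probability $q+Y_{ij}$, clipped to $[0,1]$.
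\item Run the algorithm on $A$. Output ``planted'' if and only if $\|\one_{\hat S}^TM_c\|_\infty>s_c/(kL)$ for some $\hat S\in\mathcal L$ and some $c$.
\end{enumerate}}}
\end{center}

Step 3 is possible because, by Lemma~\ref{lem:spread}(a), the covariance of $\Psi(LW^{(0)})$ is at most $2L^{-3}I$. Call the completed noise $W^{(2)}$. Its conditional law is always $N(0,I/(2L^2))$, so it is independent of $\cH$, of $z$, and of all the variables in Lemma~\ref{lem:spread}. At a cost of $o(1)$ in each acceptance probability, we may assume that $X_0$ has exactly the laws in Lemma~\ref{lem:gauss}.

\emph{Null case.} Here $X=W^{(2)}$. Given $\cH$, the graph $A$ and the list $\mathcal L$ are therefore independent of $(M_c)$. The list has polynomial length. By Lemma~\ref{lem:spread}(c) and a union bound, the test outputs ``planted'' with probability $o(1)$.

\emph{Planted case.} Let $\Theta$ encode the labels from Lemma~\ref{lem:spread}. If \eqref{eq:flat} fails, draw the labels from $\Pi$ directly. Then $(\Theta,\cH)$ has the joint law of Lemma~\ref{lem:center}. By \eqref{eq:split}, Lemma~\ref{lem:center}(c) and Lemma~\ref{lem:spread}(b), above the diagonal
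\[
Y=\Theta F\Theta^T+W^{(1)}+W^{(2)}+\Xi,
\]
where $\Xi$ does not involve $W^{(2)}$ and $\|\Xi\|_\infty\le2n^{-4}$ with high probability. Condition on everything except $W^{(2)}$. Shifting $W^{(2)}$ by such a $\Xi$ changes its law by $O(Ln^{-3})$ in total variation. Hence $(\Theta,Y)$ is within $o(1)$ of $(\Theta,\Theta F\Theta^T+W)$, where $W=W^{(1)}+W^{(2)}$ has independent $N(0,L^{-2})$ entries and is independent of $\Theta$.

The entries of $B$ lie in $[q_0/2,1-q_0/2]$, so clipping $B_{ab}+W_{ij}$ to $[0,1]$ changes its mean by at most $e^{-cL^2}$. Thus $(\Theta,A)$ is within $o(1)$ of the block model in total variation.

Now suppose that some $\hat S\in\mathcal L$ and some $c$ satisfy
\begin{equation}\label{eq:good}
\Bigl|\,|\hat S\cap S_c|-\frac{s_c}n|\hat S|\,\Bigr|>\frac{3s_c}L .
\end{equation}
On the event in Lemma~\ref{lem:spread}(b), this gives $|\one_{\hat S}^TM_cz|>s_c/L$. Since $z$ has $k$ ones, the test then outputs ``planted.''

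So the advantage of the test is at least the probability of \eqref{eq:good} under the block model, minus $o(1)$. The conjecture forces that probability to vanish, which proves \eqref{eq:hidden}.
\end{proof}

\begin{remark}
The proof produces the Gaussian array $Y$ before the graph. The same lower bounds therefore hold when one observes the entries of $\Theta F\Theta^T$ above the diagonal with independent standard Gaussian noise, as in submatrix localization.
\end{remark}

The next two proofs pad one hidden community with known ones, a device used for multiple cliques by \citet{KVWX}.

\begin{proof}[Proof of Corollary~\ref{cor:pds}]
Suppose that for some fixed $\eta>0$ and infinitely many $n$, an algorithm has overlap at least $\eta s$ with $S_1$ with probability at least $\eta$. Let $n'=n-(r-1)s\ge n/2$. Consider the model of Example~\ref{ex:pds} on $2n'$ nodes with $\pi_1=s/n'$. It has $\min_a\pi_a\ge(2n')^{-1/2}$ and $\kappa\le2s|p-q|/\sqrt n$, so $G_1$ is hidden by Theorem~\ref{thm:main}(ii).

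For each $t=0,\dots,n'$, take the subgraph on the window $\{t+1,\dots,t+n'\}$. Append $r-1$ new communities with edges drawn as in the corollary, permute the nodes at random, and run the algorithm. List the intersections of all output sets with their windows.

The numbers of nodes of $G_1$ in the first and last windows are independent binomial variables with mean $s$. With probability at least $1/5$, the first is at most $s$ and the last is at least $s$. Consecutive windows differ in count by at most one, so some window then contains exactly $s$ nodes of $G_1$. Given the labels, the input built from the first such window has exactly the law in the corollary. Hence with probability at least $\eta/5$, some listed set has $|\hat S\cap G_1|\ge\eta s$, while $\pi_1|\hat S|=o(s)$. This contradicts \eqref{eq:hidden}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
The rank $K$ approximation $\tilde P$ satisfies $\|\tilde P-P\|\le2\|A-P\|$, and $\tilde P-P$ has rank at most $2K$. The upper bound follows from \eqref{eq:noise}, with clipping controlling the exceptional event.

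For $K\le n^{\varepsilon/2}$ the lower bound follows from \eqref{eq:glz}. Suppose then that $K>n^{\varepsilon/2}$ and $R_K(\hat P)<K/n^{1+\varepsilon}$ for infinitely many $n$. Take the graded model with $\varepsilon/2$ in place of $\varepsilon$ and
\[
q=1/2,\qquad\rho=1/K,\qquad\mu=n^{-\varepsilon/3}K/\sqrt n .
\]
Its community $S$ is hidden by Theorem~\ref{thm:graded}. Put $s=\rho n$ and $r=\lfloor K/(4J)\rfloor$, and rename each label $j\ge1$ as $(1,j)$.

Define $\omega$ by $\omega=(1-\omega)(r-1)\sum_{j=1}^J\rho^j$, so that $\omega\le1/3$. Relabel each node independently with probability $\omega$, giving it a label $(l,j)$ with $2\le l\le r$ and $1\le j\le J$, chosen with probability proportional to $\rho^j$. Resample all pairs that meet a relabeled node. Use the probability $1/2+\mu jj'$ for labels $(l,j)$ and $(l,j')$ with the same $l$, and $1/2$ otherwise. These steps do not use the original labels.

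The result is an SBM with $rJ+1\le K$ blocks. Each label $(l,j)$, $1\le l\le r$, has probability $(1-\omega)\rho^j$, so the model is symmetric in $l$. Let $S'\subseteq S$ be the set of nodes with $l=1$. With high probability $s/2\le|S'|\le2s$. Applying $\hat P$ to the new graph and using the symmetry,
\[
\E\sum_{i\in S'}\sum_{j\ne i}(\hat P_{ij}-P_{ij})^2\le\frac{Kn^{1-\varepsilon}}r=o(\mu^2s^2).
\]
So some row $i\in S'$ has squared error $o_P(\mu^2s)$. For this $i$, the set $\hat S_i=\{j:\hat P_{ij}>(1+\mu)/2\}$ differs from $S'$ in $o_P(s)$ nodes. The list $\hat S_1,\dots,\hat S_n$ then violates \eqref{eq:hidden} for $S$.
\end{proof}

\section{Concluding remarks}\label{sec:disc}

In dense block models with a fixed number of communities of size at least $\sqrt n$, two simple statistics decide whether anything can be recovered in polynomial time. The lower bounds rest on hardness conjectures, as such bounds must at present. They leave three questions open.

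The first concerns sparsity. Deleting edges at random extends the lower bounds to edge densities $n^{-o(1)}$, with a loss of $n^{o(1)}$ in the threshold. At polynomially small densities this does not reach the spectral threshold, so we do not settle the sparse case of the recovery conjecture.

The second concerns many communities. Corollary~\ref{cor:pds} needs a constant fraction of the nodes to form a background. If polynomially many equal communities cover all the nodes, then knowing all but one reveals the last, and our padding argument fails.

The third concerns what happens above the threshold. Theorem~\ref{thm:main}(i) splits the graph once, and the pieces can be split again. To describe the finest partition that can be found, one would need lower bounds for pieces of very different sizes. This seems to call for a planted clique assumption with unequal parts.

\appendix
\section{Technical proofs}

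\subsection{Proof of Lemma~\ref{lem:center}}\label{app:center}

By Auerbach's lemma, $\reals^K$ has a basis $f_1,\dots,f_K$ with $\|f_l\|_*=1$ in which every coordinate of every $f$ is at most $\|f\|_*$ in absolute value. Let $R$ be the matrix with columns $f_l$.

\emph{Step 1: The observations.} Put $\tau_t=2^{-t}L^{-3}$ and $t_n=\lceil4\log_2n\rceil$. Let
\[
H_t=\tau_t\Theta R+\Gamma_t,\qquad1\le t\le t_n,
\]
where the $\Gamma_t$ are independent $n\times K$ standard Gaussian matrices. Given $H_1,\dots,H_t$, the labels are independent. By Bayes' rule, $g_i$ has law $\Pi_t(i,a)=\pi_ap_{t,i}(a)$, where
\[
p_{t,i}=\frac{e^{\zeta_{t,i}}}{\sum_a\pi_ae^{\zeta_{t,i}(a)}},\qquad
\zeta_{t,i}=\sum_{u\le t}\sum_{l\le K}\Bigl(\tau_uH_u(i,l)f_l-\frac{\tau_u^2}2f_l^2\Bigr).
\]
Thus $p_{0,i}=\one$. We also set $p_{-1,i}=0$ and $\Pi_{-1}=0$, and we take $\Pi=\Pi_{t_n}$.

With high probability, all entries of all the $H_t$ are at most $L$ in absolute value. Call this event $\mathcal E$. On $\mathcal E$,
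\[
\|\zeta_{t,i}-\zeta_{t-1,i}\|_*\le2KL\tau_t,\qquad\|\zeta_{t,i}\|_*\le2KL^{-2}.
\]
For $\|\zeta\|_*,\|\zeta'\|_*\le1$, submultiplicativity gives $\|e^\zeta\|_*\le e$ and $\|e^\zeta-e^{\zeta'}\|_*\le e\|\zeta-\zeta'\|_*$. Also $|\sum_a\pi_af(a)|\le\|f\|_*$ for every $f$, and $\sum_a\pi_ae^{\zeta(a)}\ge1/e$. So the map from $\zeta$ to $p$ is Lipschitz on the unit ball, with an absolute constant. Therefore, on $\mathcal E$,
\begin{equation}\label{eq:inc}
\|p_{t,i}-p_{t-1,i}\|_*\le CL\tau_t\qquad(t\ge1).
\end{equation}
Summing over $t$ proves (b).

\emph{Step 2: The coefficients.} For $0\le t<t_n$, define the $n\times K$ matrix $D_t$ by
\[
(\Pi_t-\Pi_{t-1})F=\tau_{t+1}D_tR^T .
\]
Row $i$ of the left side is the function $n^{-1/2}\cF(p_{t,i}-p_{t-1,i})$, and row $i$ of $\tau_{t+1}D_t$ lists its coordinates in the basis. By admissibility,
\[
\|D_t\|_F\le\frac{\sqrt K\,\delta}{\tau_{t+1}}\max_i\|p_{t,i}-p_{t-1,i}\|_* .
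\]
This gives $\|D_0\|_F\le C\delta L^3$. By \eqref{eq:inc} it also gives $\|D_t\|_F\le C\delta L$ on $\mathcal E$ for $t\ge1$. Replace $D_t$ by zero whenever $\|D_t\|_F>L^{-2}$. This changes nothing on $\mathcal E$, and $D_t$ remains a function of $H_1,\dots,H_t$.

\emph{Step 3: The array $Z$.} Let $\Lambda_t$ be the linear map that sends an $n\times K$ matrix $H$ to the entries of $D_tH^T+HD_t^T$ above the diagonal. Its norm is at most $2L^{-2}$. With $v=1/(2L^2)$, it follows that always
\[
\Sigma:=\sum_{t=0}^{t_n-1}\Lambda_t\Lambda_t^*\preceq4t_nL^{-4}I\preceq vI .
\]
Let $W'$ be an independent standard Gaussian array. Define $\cH=(H_1,\dots,H_{t_n},W')$ and
\[
Z=\sum_t\Lambda_t(H_{t+1})+(vI-\Sigma)^{1/2}W',\qquad
W^{(1)}=\sum_t\Lambda_t(\Gamma_{t+1})+(vI-\Sigma)^{1/2}W' .
\]
One samples $\cH$ by drawing $\Theta$, forming the $H_t$, and discarding $\Theta$. Since $W'$ is independent of the rest, (a) holds.

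On $\mathcal E$ we have $D_t(H_{t+1}-\Gamma_{t+1})^T=(\Pi_t-\Pi_{t-1})F\Theta^T$. The sum telescopes, so above the diagonal
\[
Z-W^{(1)}=\Pi_{t_n-1}F\Theta^T+\Theta F\Pi_{t_n-1}^T .
\]
By \eqref{eq:inc}, replacing $\Pi_{t_n-1}$ with $\Pi$ changes each entry by at most $CL\tau_{t_n}\le n^{-4}$.

\emph{Step 4: The noise is exactly Gaussian.} Fix an array $y$. Integrating over $W'$,
\[
\E\bigl[e^{\mathrm i\langle y,W^{(1)}\rangle}\bigm|\Theta\bigr]
=e^{-v\|y\|^2/2}\,\E\Bigl[\prod_{t=0}^{t_n-1}\exp\Bigl(\mathrm i\langle\Lambda_t^*y,\Gamma_{t+1}\rangle+\tfrac12\|\Lambda_t^*y\|^2\Bigr)\Bigm|\Theta\Bigr].
\]
The map $\Lambda_t$ is determined by $(\Theta,\Gamma_1,\dots,\Gamma_t)$, and $\Gamma_{t+1}$ is independent of these. So each factor is bounded and has conditional mean one given the past. The expectation of the product is one. Hence $W^{(1)}$ is $N(0,vI)$ given $\Theta$, which proves (c). \qed

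\subsection{Proof of Lemma~\ref{lem:gauss}}\label{app:gauss}

By a \emph{cell} we mean a part in the partite case and the whole vertex set in the ordinary case. Enlarge each cell by a factor of four, and give each position $\alpha$ an independent fair bit $d_\alpha$. With high probability, at least a quarter of the bits in every cell are ones. Place the original vertices of each cell uniformly at random among its positions with $d_\alpha=1$. Form a symmetric binary matrix with diagonal $d$, with the original edges between these positions, and with independent fair bits elsewhere.

Under the null hypothesis, the result is within $o(1)$ of a matrix of independent fair bits. Under the alternative, compare it with the target law: choose $z$, set the entries with $z_\alpha z_\beta=1$ to one, including those on the diagonal, and use fair bits elsewhere. Given $d$, the two laws agree, because in both the clique is uniform among the allowed sets inside $\{\alpha:d_\alpha=1\}$.

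In the target law, $d$ has density $\E_z\prod_{\alpha:z_\alpha=1}2d_\alpha$ with respect to fair bits. With $z'$ an independent copy of $z$, its second moment is
\[
\E2^{\langle z,z'\rangle}\le\bigl(1+k/(4N)\bigr)^k=1+o(1).
\]
This is an equality in the partite case. In the ordinary case it follows from the comparison between sampling with and without replacement [\citet{Hoe}]. So the two laws differ by $o(1)$ in total variation.

Next let $\phi$ be the standard normal density, and let $h_1$ be the density of $N(1/L,1)$ conditioned to be at most $L/2$. Then $h_1\le(1+o(1))e^{1/2}\phi\le2\phi$, so $h_0=2\phi-h_1$ is a density. Replace each bit $b$ on or above the diagonal by an independent draw from $h_b$, which can be done by rejection sampling. A fair bit becomes exactly $N(0,1)$. A one becomes $N(1/L,1)$ up to $e^{-cL^2}$ in total variation. Multiplying by $L$ gives $X_0$. \qed

\subsection{Proof of Lemma~\ref{lem:spread}}\label{app:spread}

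In both settings, $M_c$ will have independent centered entries bounded by a constant $C_0$. The variances in each row and in each column will sum to at most $Cw_c$, where $w_c=s_c/k\ge L^6/2$.

These facts give (c). By Bernstein's inequality, each coordinate of $\one_{\hat S}^TM_c$ exceeds $w_c/L$ in absolute value with probability at most $2e^{-cw_c/L^2}\le e^{-cL^4}$, and there are $4N$ coordinates. The matrix Bernstein inequality [\citet{Tro}] also gives
\[
\pr(\|M_c\|\ge x)\le(n+4N)\exp\Bigl(-\frac{x^2}{2Cw_c+2C_0x/3}\Bigr).
\]
So with high probability
\begin{equation}\label{eq:M}
\|M_c\|^2\le CLs_c/k\qquad\text{for all }c .
\end{equation}
We will check that \eqref{eq:M} implies $\|\Psi\|\le CL\delta\sqrt n/k\le CL^{-3}$ for the Frobenius norms. Setting $\Psi$ to zero whenever its norm exceeds $L^{-5/2}$ then gives (a), and alters $\Psi$ with probability $o(1)$.

\emph{The setting of Theorem~\ref{thm:main}.} Divide $[n]$ into $k$ blocks of size at most $m$, and match them with the $k$ parts of $[4N]$. For each node $i$ and each $\alpha$ in the matching part, draw an independent label $g_{i\alpha}$ from row $i$ of $\Pi$. Set
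\[
M_a(i,\alpha)=\one\{g_{i\alpha}=a\}-\Pi_{ia},
\]
and let all other entries be zero. By \eqref{eq:flat}, the variance sums are at most $8m\pi_a\le Cw_a$. Define
\[
\Psi(X)=\sum_{a,b}F_{ab}M_aXM_b^T .
\]
By \eqref{eq:M} and \eqref{eq:entry},
\[
\|\Psi\|\le\frac{CLn}k\sum_{a,b}|F_{ab}|\sqrt{\pi_a\pi_b}\le\frac{CL\sigma\sqrt n}k .
\]

Let $g_i=g_{i\alpha}$, where $\alpha$ is the unique index with $z_\alpha=1$ in the part matched with $i$. These labels are independent with the required laws. The vector $M_az$ is column $a$ of $U$, so $\Psi(zz^T)=UFU^T$. Finally,
\[
|\hat S\cap G_a|-\pi_a|\hat S|-\one_{\hat S}^TM_az=\sum_{i\in\hat S}(\Pi_{ia}-\pi_a),
\]
which is at most $s_a/L$ in absolute value. This proves (b).

\emph{The setting of Theorem~\ref{thm:graded}.} For each $i$, define $\nu_{i1},\dots,\nu_{iJ}$ by the formal expansion
\[
\log\Bigl(1+\sum_{j=1}^J\frac{\Pi_{ij}}{\Pi_{i0}}y^j\Bigr)=\sum_{j=1}^J\nu_{ij}y^j+O(y^{J+1}).
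\]
By \eqref{eq:flat}, $\Pi_{ij}/\Pi_{i0}=\rho^j(1+o(1))$ uniformly. Substitute $x=\rho y$ and use $-\log(1-x)=\sum_jx^j/j$. Since $J$ is fixed, this shows that $\nu_{ij}=\rho^j(1/j+o(1))$, which is positive.

Let $V_i$ be compound Poisson with jumps of size $j$ at rate $\nu_{ij}$. Comparing generating functions shows that $V_i$, conditioned on $V_i\le J$, has law $(\Pi_{ij})_j$. Moreover $\E\rho^{-V_i}\le\exp(\sum_j\nu_{ij}\rho^{-j})\le C$, and so
\begin{equation}\label{eq:tail}
\E[V_i;V_i>J]\le(J+1)\rho^{J+1}\,\E\rho^{-V_i}\le Cn^{-5}.
\end{equation}

For $i\in[n]$ and $\alpha\in[4N]$, draw independent compound Poisson variables $\xi_{i\alpha}$ with rates $\nu_{ij}/k$. Set
\[
M(i,\alpha)=\min(\xi_{i\alpha},J)-\E\min(\xi_{i\alpha},J),\qquad\Psi(X)=\mu MXM^T .
\]
Each entry of $M$ has variance at most $C\rho/k$, which gives the variance sums. By \eqref{eq:M}, $\|\Psi\|\le CL\mu\rho n/k\le CL\delta\sqrt n/k$.

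Given $z$, the sums $\sum_\alpha z_\alpha\xi_{i\alpha}$ are independent and distributed as the $V_i$. Let $g_i$ equal this sum if it is at most $J$, and otherwise draw $g_i$ afresh from row $i$ of $\Pi$. The labels then have exactly the required laws. Write $\bar g_i=\sum_jj\Pi_{ij}$. By \eqref{eq:tail}, with high probability no fresh draw is needed, and $k\,\E\min(\xi_{i\alpha},J)=\bar g_i+O(n^{-5})$. Hence, with high probability,
\[
(Mz)_i=g_i-\bar g_i+O(n^{-5})\qquad\text{for all }i.
\]
Since $(UFU^T)_{ij}=\mu(g_i-\bar g_i)(g_j-\bar g_j)$, the first claim in (b) follows.

For the second claim, let $s$ be the expected size of $S$ in the model. The quantity to be bounded is at most
\[
\sum_i\bigl|g_i-\one\{g_i\ge1\}\bigr|+\sum_i\bigl|\bar g_i-s/n\bigr|+O(n^{-4}).
\]
The first sum has mean $O(n\rho^2)$. The second is at most $n\rho/L+O(n\rho^2)$. As $\rho\le n^{-\varepsilon}$, the total is at most $2s/L$ with high probability. \qed

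\subsection{Proof of Theorem~\ref{thm:main}(i)}\label{app:upper}

We give a finite family of polynomial time clusterings, depending only on $K$ and $\varepsilon$. We show that every subsequence has a further subsequence along which one of them has separation $1-o_P(1)$. Using, for each $n$, the member with the largest expected separation then proves the claim. So we may assume that either $\sigma\to\infty$, or $\sigma$ is bounded and $\theta\ge n^\varepsilon$.

\emph{Case 1: $\sigma\to\infty$.} Let $\hat v$ be a unit eigenvector of $\bar A=A-q\one\one^T$ whose eigenvalue $\hat\lambda$ is largest in absolute value. Apply $K$-means to the entries of $\hat v$, which can be done exactly in one dimension. Let $\bar v$ be the vector of fitted centers.

Put $Q=\Theta F\Theta^T$. Since $n_a=(1+o_P(1))n\pi_a$, we have $\|Q\|=(1+o_P(1))\sigma\sqrt n$. From $\pi^TF\pi=0$ and \eqref{eq:entry} we also get $\one^TQ\one/n=o_P(\sigma\sqrt n)$. By \eqref{eq:noise}, both statements hold for $\bar A$ as well.

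The vector $v=Q\hat v/\hat\lambda$ takes a constant value $v_a$ on each $G_a$, and $\|v-\hat v\|=o_P(1)$. By the optimality of $K$-means, $\|\bar v-v\|\le2\|\hat v-v\|=o_P(1)$. With $x=\one^T\hat v/\sqrt n$, we have $|\one^T\bar A\one|/n\ge|\hat\lambda|(2x^2-1)$. Hence $x^2\le1/2+o_P(1)$, and with high probability the squared distance from $v$ to the constant vectors is at least $1/3$.

Let $G_b$ be the largest community. Then some $a$ has $n_a(v_a-v_b)^2\ge1/(3K)$. It follows that only $o_P(n_a)$ nodes have $|\bar v_i-v_i|\ge|v_a-v_b|/2$. The clusters whose centers are closer to $v_a$ than to $v_b$ therefore contain almost all of $G_a$ and almost none of $G_b$.

\emph{Case 2: $\sigma$ is bounded and $\theta\ge n^\varepsilon$.} Call a rooted tree a \emph{branch} if its root has exactly one child. Every $\varphi_T$ is a product of functions of branches. We will use $\|f\|_\infty\le n^{1/4}\|f\|_\pi$.

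\emph{A branch of bounded size suffices.} Put $\gamma=n^{\varepsilon/2}$. Since $\theta>\gamma$, some branch satisfies $\|\varphi_T\|_\infty\ge\gamma^{e(T)-1/2}$. Take one with the fewest edges. Consider any path from its root to a leaf, with $h$ edges and with $u$ branches hanging from it. Then $\varphi_T$ is obtained from $\one$ by $h$ applications of $\cF$ and $u$ multiplications by functions of smaller branches. By minimality and $\sigma\le\gamma^{1/2}$,
\[
\gamma^{e(T)-1/2}\le\|\varphi_T\|_\infty\le n^{1/4}\sigma^h\gamma^{e(T)-h-u/2}\le n^{1/4}\gamma^{e(T)-(h+u)/2}.
\]
So $h+u\le1+1/\varepsilon$. This bounds the depth and the degrees of $T$, and hence its size, in terms of $\varepsilon$. Also $\|\varphi_T\|_\infty\ge\gamma^{1/2}\to\infty$.

Passing to a subsequence, we may therefore fix a branch $T$, of size bounded in terms of $\varepsilon$, with two properties: $\|\varphi_T\|_\infty\to\infty$, and $\|\varphi_{T'}\|_\infty$ is bounded for every branch $T'$ with fewer edges. Write $e=e(T)$.

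\emph{The statistic.} For a node $i$, choose $e$ disjoint groups of $n'=\lfloor(n-1)/e\rfloor$ other nodes, one group for each nonroot vertex of $T$. Let
\[
X_i=n^{e/2}(n')^{-e}\sum_\iota\prod_{uv\in T}\bigl(A_{\iota(u)\iota(v)}-q\bigr),
\]
where $\iota$ sends the root to $i$ and every other vertex into its group. Then $\E[X_i\mid g_i=a]=\varphi_T(a)$. We claim that the conditional variance is bounded.

Expand $X_i^2$ over pairs $(\iota,\iota')$, and let $O$ be the set of vertices on which they agree. The pairs for which $O$ is only the root contribute at most $\varphi_T(a)^2$ to the second moment.

Fix any other $O$. For a component $D$ of $T\setminus O$, let $h_D$ be the expected product of $F$ over the edges meeting $D$, given the labels on $O$. Each edge inside $O$ gives a factor at most one, and there are at most $(n')^{e+\sum_D|D|}$ pairs. So the contribution of $O$ is at most
\begin{equation}\label{eq:var}
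C\,\E\Bigl[\prod_Dn^{|D|}h_D^2\Bigm|g_{\rm root}=a\Bigr].
\end{equation}
A component $D$ has one neighbor in $O$ above it and some number $c\ge0$ of neighbors below it. Put $\tilde h_D=n^{(|D|+c)/2}h_D$, so that its factor in \eqref{eq:var} is $n^{-c}\tilde h_D^2$. If $c=0$, then $\tilde h_D$ is the function of a smaller branch, and is bounded.

If $c\ge1$, build $\tilde h_D$ from the bottom up, as a function of the current label and the labels of the lower neighbors. Measure it in $L^2$ of the product of copies of $\pi$. Each lower neighbor starts with the kernel $\sqrt nF$, of norm at most $\sqrt K\sigma$. Applying $\cF$, or multiplying by the function of a smaller branch, costs a bounded factor. There are $c-1$ products of two functions that involve disjoint sets of lower neighbors, and each costs at most $(\min_a\pi_a)^{-1/2}\le n^{1/4}$. Fixing the label of the upper neighbor costs one more such factor. Hence the mean of $\tilde h_D^2$ given the upper label is at most $Cn^{c/2}$.

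Thus each factor in \eqref{eq:var} has bounded mean given its upper label. Integrate out the components in order of decreasing depth of their upper neighbors. At each step the lower labels appear in no other remaining factor. So \eqref{eq:var} is bounded, and the claim follows.

\emph{Conclusion.} Form the two clusters $\{i:|X_i|>\|\varphi_T\|_\infty/2\}$ and its complement. Let $a$ maximize $|\varphi_T(a)|$, and let $b$ maximize $\pi_b$. Since $\varphi_T$ is $\cF$ applied to a bounded function, $|\varphi_T(b)|\le\sqrt K\|\varphi_T\|_\pi\le C$. By Chebyshev's inequality, a node of $G_a$ is in the first cluster with probability $1-o(1)$, and a node of $G_b$ with probability $o(1)$. Markov's inequality gives separation $1-o_P(1)$. \qed

\end{document}
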